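\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\GL}{\operatorname{GL}}
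\newcommand{\Cur}{\operatorname{Cur}}
\newcommand{\Vir}{\operatorname{Vir}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\red}{\mathrm{red}}

\begin{document}
\title{Proper factorization groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce factorization groups: factorization spaces in which every point can be cancelled by a collision with another point. We prove that an ind-proper universal factorization group of dimension one and finite rank, with finitely generated group of components, is up to nilpotents the Beilinson--Drinfeld Grassmannian of a reductive group. In dimension at least two, every ind-proper universal factorization group has discrete fibres. Finally, every simple vertex operator algebra of CFT type is the linearization of an ind-projective factorization group. This group is spanned by a connected factorization subspace of finite rank only when the algebra is an integrable affine vertex algebra.
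\end{abstract}

\keywords{Factorization space. Affine Grassmannian. Vertex algebra. Lie conformal algebra.}

\subjclass{17B69. 14D24. 14M15.}

\maketitle

\tableofcontents

\section{Introduction}
A factorization space attaches a space of local data to each finite set of points on a variety, and records what becomes of these data when the points collide. The basic example is the Grassmannian $\Gr_G$ of a reductive group, constructed by Beilinson and Drinfeld \cite{BD2}. It is ind-proper, and sections of line bundles on it produce the integrable affine and lattice vertex algebras (see \cite{BD1} and \cite[Chapter 20]{FBZ}). Cliff \cite{C} defined \emph{universal} factorization spaces of any dimension, as non-linear and higher-dimensional counterparts of quasi-conformal vertex algebras. This raises two questions. Which other universal factorization spaces behave like $\Gr_G$, on curves or in higher dimensions? And which vertex algebras come from them?

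In this paper we answer these questions for the ind-proper spaces which share one further property with $\Gr_G$, the existence of inverses. Call a point $y$ of the fibre \emph{invertible} if a second point can be made to collide with $y$ in such a way that the limit is the unit. A \emph{factorization group} is a unital factorization space all of whose points are invertible. In dimension one, we say that it has \emph{finite rank} if its tangent space at the unit is finitely generated over the translation operator; for $\Gr_G$ the rank is $\dim G$. No group action, line bundle or smoothness is assumed. Our main result is the following.

\begin{thm*}[Theorem \ref{thm: main}]
Let $\CY$ be an ind-proper universal factorization group of dimension one and finite rank, with fibre $Y$. Then collision makes $\pi_0(Y)$ an abelian group. If this group is finitely generated, there is a connected reductive group $G$ such that, over $\BA^1$, the factorization spaces $\CY$ and $\Gr_G$ are isomorphic on integral test schemes.

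If $Y$ is connected, then $G$ is semisimple and simply connected, and $\CY_{\red}\simeq\Gr_G$ as factorization spaces over $\BA^1$.
\end{thm*}

Thus the Cartan--Killing classification can be read off from the factorization axioms. In higher dimensions the answer is very different, and needs no hypothesis on the rank.

\begin{thm*}[Theorem \ref{thm: higher}]
An ind-proper universal factorization group of dimension $d\ge2$ has discrete fibre. Its points are the zero-cycles with coefficients in an abelian group.
\end{thm*}

So there is no higher-dimensional affine Grassmannian among ind-proper factorization groups. The known substitutes do leave this setting: they use derived geometry \cite{FHK} or flags of subvarieties \cite{HMV}, or, like the Hilbert factorization space of \cite{C}, they have no inverses.

On curves, the situation changes completely in infinite rank.

\begin{thm*}[Theorem \ref{thm: projective}, Theorem \ref{thm: converse}]
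Let $V\neq\BC$ be a simple vertex operator algebra of CFT type. The projective space $\BP(V)$ is the fibre of an ind-projective universal factorization group $\CP(V)$, which determines $V$ as a graded vertex algebra.

If $V$ is spanned by the points of a closed universal factorization subspace of finite rank, then $V_1\ne0$. If in addition the fibre of this subspace is connected, then $V$ is an integrable affine vertex algebra.
\end{thm*}

The second part is a converse to the Borel--Weil theorem for loop groups. It shows, for example, that the Moonshine module and the non-trivial Virasoro minimal models have no realization of this kind in finite rank. On the other hand, the Monster is the automorphism group of the factorization group $\CP(V^\natural)$.

The closest earlier work is of two kinds. The passage from a factorization space to a Lie conformal algebra goes back to the chiral monoids of \cite[3.10.16]{BD1}. Its infinitesimal theory has been developed by Boyallian--Guzm\'an \cite{BG} and Han--Li--Xiao \cite{HLX}; see also Guzm\'an \cite{G} on vertex ind-schemes and Tao \cite{T} on fusion of tangent vectors. Section \ref{sec: tangent} is a version of this construction without flatness assumptions. In the opposite direction, Mirkovi\'c and Mirkovi\'c--Yang--Zhao \cite{MYZ} build loop Grassmannians without using a group, by letting products collide inside \emph{local projective spaces}. Our $\CP(V)$ adapts their idea. The main algebraic input to the classification is the structure theory of finite conformal algebras, due to D'Andrea--Kac \cite{DK} and Cheng--Kac \cite{CK}.

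The proof of the first theorem rests on the study of one-parameter families of configurations which collapse to the unit. Such a family has a formal logarithm in the tangent conformal algebra. Universality forces its exponential to be a \emph{rational} loop, with poles at the points of the configuration. Invertibility says that every point of $Y$ occurs as a pole of such a loop. Properness, through a dimension count, then shows that $Y$ is stable under the Taylor expansions of all these loops, and this produces the group.

The paper is organized as follows. Section \ref{sec: background} contains the definitions, and section \ref{sec: higher} treats dimension at least two. In sections \ref{sec: tangent} and \ref{sec: loops} we construct the conformal algebra and the rational loops. The dimension count is in section \ref{sec: lattices}, and the classification is completed in section \ref{sec: group}. Section \ref{sec: examples} deals with the spaces $\CP(V)$.

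\subsection{Conventions and notation}
We work over $\BC$, and test rings are Noetherian $\BC$-algebras. An \emph{ind-scheme} is the union of a sequence of closed embeddings of separated schemes of finite type. We often use that an irreducible complex variety is not covered by countably many proper closed subsets. We write $\CO=\BC[[s]]$ and $K=\BC((s))$.

\emph{Conformal algebra} means Lie conformal algebra \cite{K1}, with products $a_{(n)}b$ for $n\ge0$ and $a_\lambda b=\sum_n\lambda^na_{(n)}b/n!$. The Virasoro conformal algebra is $\Vir=\BC[\partial]L$, and $\Cur\fs=\BC[\partial]\otimes\fs$ is the current conformal algebra of a Lie algebra $\fs$. Semisimple Lie algebras may be zero. A $\BC[\partial]$-module is \emph{finite} if it is finitely generated, and a submodule is \emph{saturated} if the quotient is torsion-free. Recall that a conformal algebra kills the torsion of each of its modules.

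\section{Background: factorization spaces and groups}
\label{sec: background}
We use the unital form of the definition in \cite{C}, written in terms of functors of points.

\begin{defn}\label{defn: space}
A \emph{factorization space} over a smooth variety $X$ assigns a set $\CY(R,S)$ to each ring $R$ and finite subset $S\subset X(R)$, functorially in $R$ and in inclusions of subsets. The set $\CY(R,\emptyset)$ is a point, whose images are denoted by $1$. We require the following.
\begin{enumerate}
\item For each finite set $I$, the pairs $\bigl((z_i)\in X(R)^I,\ y\in\CY(R,\{z_i\})\bigr)$ are the points of an ind-scheme $\CY_I$ over $X^I$.
\item \emph{Connection:} If $S\subset S'$ and every element of $S'$ is congruent modulo nilpotents to an element of $S$, then $\CY(R,S)\to\CY(R,S')$ is bijective.
\item \emph{Factorization:} If $S_1$ and $S_2$ have disjoint graphs, we are given a bijection $\CY(R,S_1)\times\CY(R,S_2)\simeq\CY(R,S_1\cup S_2)$. These bijections are functorial, associative, commutative and unital.
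\end{enumerate}
We call $\CY$ \emph{ind-proper} if each $\CY_I$ is ind-proper over $X^I$.
\end{defn}

A \emph{universal} factorization space of dimension $d$ consists of such data over all smooth families of $d$-folds, compatible with base change and \'etale pullback \cite[section 7]{C}, the units being preserved. We will only use compatibility with base change, open embeddings and isomorphisms, and we work over $X=\BA^d$.

Let $Y$ be the fibre over the origin. For $y\in Y(R)$ and $z\in\BA^d(R)$, let $y_z\in\CY(R,\{z\})$ be the translate of $y$. We write the factorization bijections as pairs, such as $(y_0,y'_z)$. Over a field $k$, an element of $\CY(k,S)$ is a \emph{configuration}: it consists of a \emph{label} in $Y(k)$ at each point of its \emph{support} $S$. If $\CY$ is ind-proper, a configuration over $K$ with support in $(s\CO)^d$ extends uniquely to $\CO$. Its value at $s=0$ lies in $Y(\BC)$ and is called its \emph{limit}.

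\begin{defn}
A \emph{null arc} is an element $\gamma\in\CY(\CO,S)$, with $\emptyset\ne S\subset(s\CO)^d$, which is equal to $1$ modulo $s$. A point $y\in Y(\BC)$ is \emph{invertible} if there are $y'\in Y(K)$ and a non-zero $z\in(s\CO)^d$ such that $(y_0,y'_z)$ extends to a null arc. A \emph{proper factorization group} is an ind-proper universal factorization space in which every point of $Y(\BC)$ is invertible.
\end{defn}

\begin{eg}
For $G$ connected reductive, $\Gr_G$ is a proper factorization group. Indeed, a point $y$ is represented by a loop $g\in G(\BC[t,t^{-1}])$. The loop $g(t)g(t-s)^{-1}$ defines a null arc with support $\{0,s\}$, whose label at $0$ is $y$.
\end{eg}

We need two general lemmas.

\begin{lem}\label{lem: support}
If $S\subset S'$ and the graphs of $S'$ lie set-theoretically in the union of the graphs of $S$, then $\CY(R,S)\to\CY(R,S')$ is bijective.
\end{lem}

\begin{proof}
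We may assume that $S'=S\cup\{w\}$. For $z\in S$, let $J_z\subset R$ be the ideal of the locus $w=z$. The product of the $J_z$ is nilpotent, so each primary component of the zero ideal contains a power of some $J_z$. Hence $\bigcap_zJ_z^m=0$ for large $m$. By the connection axiom, our map is bijective over every quotient of each $R/J_z^m$. The lemma follows, since morphisms to a scheme glue along a scheme-theoretic union of closed subschemes.
\end{proof}

\begin{lem}\label{lem: perturb}
Let $(y_0,y'_z)$ be a null arc. Let $B$ be a smooth curve with a local coordinate $u$ at a point $b$, and let $\beta:B\to\CY_I$ be a morphism with $\beta(b)=y_0$. For large $N$, the pair $(\beta(s^Nv),y'_z)$ extends to a point over $\BC[[s,v]]$ which equals $1$ at $s=v=0$. In particular, $(\beta(s^{N+1}),y'_z)$ is a null arc.
\end{lem}

\begin{proof}
The pair $(\beta,y'_z)$ maps a neighbourhood of $b$ in $B_K$ to a closed subscheme of finite type of $\CY_{I\sqcup\{*\}}$. In this subscheme choose an affine neighbourhood of the limit of the null arc. Each of its finitely many coordinates pulls back to a fraction $p(u)/q(u)$, where $p,q\in\CO[[u]]$, $q(0)\ne0$ and $p(0)/q(0)\in\CO$. If $N$ exceeds the valuation of $q(0)$, then $p(s^Nv)/q(s^Nv)$ lies in $p(0)/q(0)+sv\BC[[s,v]]$.
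\end{proof}

\section{Factorization groups in higher dimensions}
\label{sec: higher}
In this section $\CY$ is a proper factorization group of dimension $d\ge2$. We first show that collisions have no indeterminacy.

\begin{prop}\label{prop: regular}
Let $B\to Y$ and $B'\to Y$ be morphisms from a smooth curve and from a smooth variety. The map $(b,b',x)\mapsto(b_0,b'_x)$, defined for $x\ne0$, extends to a morphism $B\times B'\times\BA^d\to\CY_{\{1,2\}}$.
\end{prop}

\begin{proof}
Fix closed points $b$ and $b'$, and a null arc $(b_0,y'_z)$. Let $\Gamma$ be the point over $\BC[[s,v]]$ which Lemma \ref{lem: perturb} attaches to $B$. Consider the regular scheme
\[
T=\Spec\BC[[s,v]]\times B'\times\BA^d
\]
and its closed point $p=(s=v=0,\,b',\,x=0)$. The pair formed by $\Gamma$ and the point of $B'$ placed at $x$ is a morphism $\Phi$ from $\{x\ne0,\ x\ne z\}\subset T$ to a closed subscheme $Z\subset\CY_{\{1,2,3\}}$ of finite type. On the fibre $T_0=\{s=v=0\}$ we have $\Gamma=1$, so $\Phi|_{T_0}$ extends across $x=0$ by insertion of the unit. Choose an affine open subset of $Z$ containing the value of this extension at $p$, and let $f$ be the pullback under $\Phi$ of one of its coordinates.

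The rational function $f$ is regular at all points of $T_0\setminus\{x=0\}$ near $p$. If its polar divisor passed through $p$, it would meet $T_0$ there in codimension at most one. Since $\{x=0\}$ has codimension $d\ge2$ in $T_0$, this is impossible. So $\Phi$ extends to a neighbourhood of $p$.

This neighbourhood contains the point $p'=(v=0,\,b',\,x=0)$ with residue field $K$. Over $\CO_{T,p'}$, the point $z$ is disjoint from $0$ and $x$, and we may discard it by factorization. Thus the map in the statement becomes regular after the base change
\[
\CO_{B\times B'\times\BA^d,(b,b',0)}\to\CO_{T,p'},\qquad u\mapsto s^Nv.
\]
This homomorphism takes a regular system of parameters to a regular system of parameters, so it is faithfully flat. Hence the map was already regular at $(b,b',0)$.
\end{proof}

\begin{thm}\label{thm: higher}
Let $\CY$ be a proper factorization group of dimension $d\ge2$. Then $Y_{\red}$ is discrete. The set $Y(\BC)$ is an abelian group, and labels are added when points collide.
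\end{thm}

\begin{proof}
For $y,y'\in Y(\BC)$, let $y*y'$ be the value of $(y_0,y'_x)$ at $x=0$. Let $(y_0,y'_z)$ be a null arc. Then $y'\in Y(K)$ lifts to a smooth projective variety $B'$ mapping to $Y$, and so extends to an $\CO$-point of $B'$. Proposition \ref{prop: regular} gives $y*y'(0)=1$.

Suppose that $B\to Y$ is a non-constant map from a smooth complete curve. Cover $Y(\BC)$ by the images of countably many smooth projective varieties $B'$. For one of them, the closed subset $\{b*b'=1\}$ of $B\times B'$ dominates $B$, and so contains a complete irreducible curve $D$ dominating $B$. The morphism $D\times\BA^d\to\CY_{\{1,2\}}$ contracts $D\times\{0\}$. By the rigidity lemma it contracts $D\times\{x\}$ for all $x$ near $0$. But for $x\ne0$ the label at the origin is non-constant on $D$, a contradiction. Since $Y$ is ind-proper, $Y_{\red}$ is discrete.

A tuple of labels now defines a section of $\CY_I$ over the locus of distinct points. Its closure is finite and birational over $X^I$, hence is again a section. Taking $|I|=2,3$ shows that $*$ is commutative and associative.
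\end{proof}

\section{The tangent conformal algebra}
\label{sec: tangent}
From now on $d=1$, and $t$ is the coordinate on $\BA^1$. For $S=\{z_1,\dots,z_n\}\subset R$ we put $P(t)=\prod_i(t-z_i)$. For $y\in\CY(R,S)$, let $T_y$ be the $R$-module of lifts of $y$ to $\CY(R[\epsilon],S)$. It is the increasing union of the modules $\Hom_R(y^*\Omega_{Z/X^I},R)$, over closed subschemes $Z\subset\CY_I$ of finite type. Therefore it commutes with flat base change and is a union of submodules of finite free modules. We put $\fh=T_1Y$.

There are two ways to produce elements of $T_y$. First let $a\in\fh$, and view $y$ as an element of $\CY(R[w],S\cup\{w\})$. After inverting $P(w)$ this element is $(y,1_w)$, and $a$ gives a tangent vector $a_w$ to the second factor. For large $N$, the vector $P(w)^Na_w$ is defined over $R[w]$. By Lemma \ref{lem: support}, its reduction modulo $P(w)^M$ lies in $T_y\otimes_RR[w]/P(w)^M$. So for $f\in R[t,1/P]$ we may define
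\[
\alpha_y(a\otimes f)=\Res_{P=0}f(w)\,a_w\,dw\in T_y .
\]
Second, let $f\in R[t]$. The automorphism $t\mapsto t+\epsilon f(t)$ moves $S$ only by nilpotents. By the connection axiom, it takes $y$ to an element of $T_y$, which we call $\alpha_y(L\otimes f)$.

\begin{lem}\label{lem: alpha}
For $a\in\fh$ or $a=L$, the vector $\alpha_y(a\otimes f)$ is $R$-linear in $f$, and vanishes for $f\in P^NR[t]$ when $N$ is large. Its formation commutes with base change, translation and enlargement of $S$. If $y=(y_1,y_2)$, then $\alpha_y=(\alpha_{y_1},\alpha_{y_2})$, where each $\alpha_{y_i}$ is extended by continuity.
\end{lem}

\begin{proof}
Everything follows from the construction, except the vanishing for $a=L$. For this, work over $R[c]$ and take $0\le j<n$. The vector field $t^j(1-cP)^{-1}\partial_t$ is defined on an open set containing $S$, so by universality it gives an element of $T_y\otimes\BC[c]$. Reducing modulo powers of $c$, we see that the coefficient of $c^m$ is $\alpha_y(L\otimes t^jP^m)$. This must vanish for large $m$.
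\end{proof}

Let $U$ be the coalgebra of distributions on $Y$ supported at $1$; its space of primitive elements is $\fh$. For $S=\{0\}$, the assignments $y\mapsto\alpha_y(a\otimes f)$ are vector fields on $Y$, and so act on $U$ by coderivations. Write $L(f)$ for the action of $L\otimes f$, and put $\partial=L(1)$. We say that $\CY$ has \emph{finite rank} if $\fh$ is a finite $\BC[\partial]$-module.

\begin{prop}\label{prop: vertex}
The space $U$ is a vertex algebra with translation operator $\partial$, in which the mode $a_{(n)}$ of $a\in\fh$ is the action of $a\otimes t^n$. The subspace $\fh$ is a torsion-free conformal subalgebra. The operators $L_{(n)}=L(t^n)$ define an action of $\Vir$ on $\fh$ by conformal derivations.
\end{prop}

\begin{proof}
Let $\CD(R,S)$ be the module of distributions along the unit section. It is the union of the modules $\Hom_R(\CO_Z,R)$, where $Z$ runs over infinitesimal neighbourhoods of the unit in closed subschemes of finite type. It is functorial in $R$ and $S$, commutes with flat base change, and is a union of submodules of free modules. It equals $U\otimes R$ when $S$ is a non-empty set of nilpotents. Factorization gives a product of distributions with disjoint supports.

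For $u,v\in U$ and large $N$, the product $z^Nu_zv_0$ belongs to $\CD(\BC[z],\{z,0\})$. Reducing modulo all powers of $z$ and dividing by $z^N$, we get a series $u(z)v\in U((z))$. The unit axioms give $1(z)=\mathrm{id}$ and $u(z)1\in u+zU[[z]]$. For the same $N$ and any $c\in U$, the product $(z-w)^Nu_zv_wc_0$ is defined over $\BC[z,w,1/zw]$, and hence over $\BC[z,w]$ after multiplication by a power of $zw$. To find its Taylor series we may first reduce modulo powers of $w$, which replaces $v_wc_0$ by $v(w)c$, and then expand in $z$. We may also proceed in the opposite order. Hence $(z-w)^N[u(z),v(w)]=0$.

Automorphisms of the line can be composed, and they respect products. This gives
\begin{equation}\label{eq: L}
[L(f),L(h)]=L(f'h-fh'),\qquad[L(f),u(z)]=\bigl(L(f(z+t))u\bigr)(z).
\end{equation}
Since $u_{z+\epsilon}=(u+\epsilon\partial u)_z$, we also have $(\partial u)(z)=\partial_zu(z)$. Thus $U$ is a vertex algebra. The description of $a_{(n)}$ is the definition of $\alpha$. For $n\ge0$, the coderivations $a_{(n)}$ and $L_{(n)}$ kill $1$, so they preserve $\fh$. The claim about $\Vir$ follows from \eqref{eq: L} and Lemma \ref{lem: alpha}.

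Finally, a torsion element $a\in\fh$ is killed by $\Vir$, so $\partial a=0$. Then $a_z-a_0\in\CD(\BC[z],\{z,0\})$ has zero Taylor series, so it is zero. Factorization over $z\ne0$ gives $a=0$.
\end{proof}

\section{Null arcs and rational loops}
\label{sec: loops}
In this section and the next two, $\CY$ is a proper factorization group of dimension one and finite rank. Put $\fe=\Vir\ltimes\fh$. For a $\BC[\partial]$-module $M$ and a differential algebra $F$ of functions of $t$, let
\[
M(F)=(M\otimes F)/\langle\partial m\otimes f+m\otimes f'\rangle .
\]
A basis of $M$ identifies $M(F)$ with a free $F$-module, and $\BC[\partial]$-linear maps become differential operators with constant coefficients. If $M$ is a conformal algebra, then $M(F)$ is a Lie algebra under
\begin{equation}\label{eq: bracket}
[a\otimes f,b\otimes h]=\sum_{j\ge0}a_{(j)}b\otimes f^{(j)}h/j! .
\end{equation}
We write $L$ for $L\otimes1$, so that $\ad L=-\partial_t$. By Proposition \ref{prop: vertex}, the Lie algebra $\fh(\BC[t,t^{-1}])\oplus\Vir(\BC[t])$ acts on $U$.

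Choose a basis of $\fh$, for the moment arbitrarily, and adjoin $L$ to it. Expressions such as $P^N\fe(R[t])$ refer to this basis. For $y\in\CY(R,S)$, we use the basis to extend $\alpha_y$ additively, and we define the \emph{stabilizer}
\[
\Lambda_y=\ker\bigl(\alpha_y:\fh(R[t,1/P])\oplus\Vir(R[t])\to T_y\bigr).
\]
It contains $P^N\fe(R[t])$ for large $N$.

Let $\gamma$ be a null arc with support $S$. Modulo $s^n$, it is a point of the formal neighbourhood of $1$ in $Y$, that is, a group-like element of $U\otimes\CO/s^n$. Two lifts of such a point to $\CO/s^{n+1}$ differ by an element of $\fh$. By induction, there is a unique series
\[
\xi=\sum_{m\ge1}s^m\,\xi_m\otimes t^{-1},\qquad\xi_m\in\fh,
\]
such that $\gamma\equiv\exp(\xi)\cdot1$ modulo every power of $s$. The series $\xi$ and the support $S$ determine $\gamma$. We regard $\xi$ as an element of $\fh(t^{-1}\CO[[t^{-1}]])$, and call
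\[
g=\exp(\ad\xi)
\]
the \emph{loop} of $\gamma$. It is an automorphism of $\fe(\CO((t^{-1})))$ and of $\fe(K((t^{-1})))$. We embed rational functions in these rings by expanding them at infinity.

\begin{lem}\label{lem: stabilizer}
An element $\eta\in\fh(K[t,1/P])\oplus\Vir(K[t])$ lies in $\Lambda_{\gamma_K}$ if and only if $g^{-1}\eta\in\fe(K[t])$. In particular, for large $N$,
\begin{equation}\label{eq: polynomial}
g^{-1}\bigl(P^N\fe(K[t])\bigr)\subset\fe(K[t]).
\end{equation}
\end{lem}

\begin{proof}
We may assume that $\eta$ has coefficients in $\CO[t,1/P]$. The vector $\alpha_\gamma(\eta)$ vanishes over $K$ if and only if it vanishes modulo every $s^n$. Modulo $s^n$ it is $\eta\exp(\xi)1=\exp(\xi)(g^{-1}\eta)1$. The stabilizer of $1$ consists exactly of the polynomial elements, because $(a\otimes t^{-j-1})1=\partial^ja/j!$ and $\fh$ is free.
\end{proof}

\begin{defn}\label{defn: g}
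Let $\fg\subset\fh$ be the smallest saturated conformal subalgebra containing the elements $\xi_m$ for all null arcs. Let $\fr$ be its solvable radical.
\end{defn}

We will also use the logarithmic derivative of the loop,
\[
A=g^{-1}L-L=\sum_{m\ge1}s^mA_m\otimes t^{-1},\qquad A_m\in\fg .
\]
Here $A_m-\partial\xi_m$ lies in the conformal subalgebra generated by $\xi_1,\dots,\xi_{m-1}$. By induction on $m$, \emph{$\fg$ is also the smallest saturated conformal subalgebra containing all the $A_m$.} Applying $\ad$ to the definition of $A$ gives
\begin{equation}\label{eq: log derivative}
g^{-1}[\partial_t,g]=-\ad A .
\end{equation}

\begin{lem}\label{lem: no Vir}
There is no surjective homomorphism $p:\fg\to\Vir$.
\end{lem}

\begin{proof}
Suppose that $p$ exists, and consider a null arc. The operator $\exp(-\ad p(\xi))$ is the pullback of vector fields along a change of variable $\varphi\in t+t^{-1}K[[t^{-1}]]$. It sends $f$ to $f(\varphi)/\varphi'$. Choose $a\in\fg$ lifting the generator of $\Vir$, and apply \eqref{eq: polynomial} to $a\otimes P^{N'}t^j$ for large $N'$. As $\fg$ is a direct summand of $\fe$, the result lies in $\fg(K[t])$. Therefore
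\[
\varphi^j\cdot P(\varphi)^{N'}/\varphi'\in K[t]\qquad\text{for all }j\ge0 .
\]
So $\varphi$ is rational and integral over $K[t]$, and hence $\varphi=t$. Thus $p(\xi)=0$ for every null arc. The kernel of $p$ is saturated, which contradicts the definition of $\fg$.
\end{proof}

We now recall four results from \cite{DK} and \cite{CK}. They are stated in \cite[Theorems 3.2, 3.4, 3.5 and 4.2]{K2}.
\begin{enumerate}
\item[(i)] On a non-zero finite module over a finite solvable conformal algebra, the operators $a_{(n)}$ have a common eigenvector.
\item[(ii)] A finite semisimple conformal algebra is a direct sum of algebras $\Cur\fs$ and $\Vir\ltimes\Cur\fs$, with $\fs$ semisimple.
\item[(iii)] A finite conformal algebra with a faithful finite irreducible module either has $\Vir$ as a quotient, or is $\Cur\fs\oplus\fc$ with $\fs$ semisimple and $\fc$ central.
\item[(iv)] For $\fs$ semisimple, a non-trivial finite irreducible $\Cur\fs$-module is $\BC[\partial]\otimes E$, where $E$ is an $\fs$-module and $a_\lambda e=ae$ for $a\in\fs$ and $e\in E$.
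\end{enumerate}
By (ii) and Lemma \ref{lem: no Vir}, we can fix an isomorphism $\fg/\fr\simeq\Cur\fs$ with $\fs$ semisimple. In particular, $\fr$ is saturated.

\begin{lem}\label{lem: filtration}
The chain $\fr\subset\fg\subset\fh\subset\fe$ can be refined to a filtration $0=F_0\subset\dots\subset F_r=\fe$ by $\fg$-submodules, with $F_i/F_{i-1}=\BC[\partial]\otimes E_i$, such that the operators $a_{(n)}$ preserve $E_i$ for $a\in\fg$ and are scalars on $E_i$ for $a\in\fr$.
\end{lem}

\begin{proof}
It suffices to find a non-zero saturated submodule of the required form in any non-zero finite torsion-free $\fg$-module. Take a non-zero saturated submodule $M$ of minimal rank. We may assume that the action on $M$ is non-trivial. Every non-zero submodule of $M$ has torsion quotient, and so contains $M'=\sum_n\fg_{(n)}M$. Hence $M'$ is irreducible, of finite codimension, and with non-trivial action.

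By (iii) and Lemma \ref{lem: no Vir}, $\fg$ acts on $M'$ through some $\Cur\fs'\oplus\fc$, and $\fr$ maps into $\fc$. If $\fc$ acts trivially, then $M'=\BC[\partial]\otimes E$ has the required form by (iv). Otherwise use (i) to choose a non-zero common eigenspace $E$ for the operators $c_{(n)}$, $c\in\fc$. It is stable under $\fg$, and its eigenvalue $\chi$ is non-zero by irreducibility. The formula $c_\lambda(q(\partial)e)=\chi(c,\lambda)q(\partial+\lambda)e$ shows, on comparing top coefficients in $\lambda$, that $\BC[\partial]\otimes E\to M'$ is injective. So again $M'=\BC[\partial]\otimes E$ has the required form.

If $M\ne M'$, there are $m\in M\setminus M'$ and $c\in\BC$ with $(\partial+c)m\in M'$. After subtracting an element of $M'$ from $m$, we have $(\partial+c)m=e$ with $0\ne e\in E$. Then $(\partial+\lambda+c)a_\lambda m=a_\lambda e\in E[\lambda]$, while $a_\lambda m\in M'[\lambda]$. This forces $a_\lambda e=0$ for all $a\in\fg$, contrary to the irreducibility of $M'$. Thus $M=M'$.
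\end{proof}

From now on we use a basis of $\fe$ which lifts bases of the spaces $E_i$. By \eqref{eq: bracket}, elements of $\fg(F)$ act on $\fe(F)=\bigoplus_iE_i\otimes F$ by block upper triangular matrices of differential operators, in which the block $(i,j)$ has order at most $\kappa(j-i)$. Here $\kappa$ is a fixed integer. Call such matrices \emph{triangular operators}; they form an algebra.

\begin{prop}\label{prop: rational}
Let $\gamma$ be a null arc. Then $g$ and $g^{-1}$ are triangular operators, and the coefficients of $g^{\pm1}-1$ lie in $s\CO[t,1/P]$ and vanish at infinity. Moreover $\Lambda_{\gamma_K}=g\,\fe(K[t])$.
\end{prop}

\begin{proof}
The exponential series shows that $g^{\pm1}-1$ are triangular operators with coefficients in $st^{-1}\CO[[t^{-1}]]$. A differential operator which preserves polynomials has polynomial coefficients. So by \eqref{eq: polynomial}, the coefficients of $g^{-1}$, and hence those of $A$, lie in $K[t,1/P]$. By \eqref{eq: log derivative}, the determinant of each diagonal block of $g^{-1}$ has logarithmic derivative in $K[t,1/P]$, so it has no zeros outside $S$. Hence $g$ also has coefficients in $K[t,1/P]$. Since $P$ is monic, $K[t,1/P]\cap s\CO((t^{-1}))=s\CO[t,1/P]$. The last claim now follows from Lemma \ref{lem: stabilizer}, as $g$ acts trivially on $(\fe/\fh)(K[t,1/P])$.
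\end{proof}

\section{Families of stabilizers}
\label{sec: lattices}
For a point $y$ of $Y$ over a field $k$, we identify $\Lambda_y$ with its closure in $\fe(k((t)))$. By Lemma \ref{lem: alpha}, the stabilizer of a configuration consists of the sections whose expansion at each point of the support lies in the stabilizer of the label. Let $g_x$ be the operator obtained from $g$ by substituting $x+t$ for $t$ in its coefficients. If $y$ is the label of a null arc at $z$, then Proposition \ref{prop: rational} gives
\begin{equation}\label{eq: local}
\Lambda_y=g_z\,\fe(K[[t]]).
\end{equation}
Because $\CY$ is a group, this applies to \emph{every} $y\in Y(\BC)$, after extension of scalars to $K$. In particular, $\Lambda_y$ is a lattice, and its graded pieces $\gr_i\Lambda_y\subset E_i((t))$ are $\BC[[t]]$-submodules.

\begin{prop}\label{prop: continuity}
Let $R$ be reduced and of finite type, and let $y\in\CY(R,S)$. There is an $N$ such that all the stabilizers $\Lambda_{y(p)}$, $p\in\Spec R$, lie between the fibres of $P^N\fe(R[t])$ and $P^{-N}\fe(R[t])$. For each $i$, their intersections with $F_i$ are the fibres of a subbundle of $P^{-N}F_i(R[t])/P^NF_i(R[t])$.
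\end{prop}

\begin{proof}
For a configuration over a field $k$, let $\ind_i$ be the dimension of $\Lambda\cap F_i(k[t,1/P])$ relative to $F_i(k[t])$. It is the sum of contributions from the labels, and is unchanged by field extension. For a null arc it is zero. Indeed, by \eqref{eq: local} it is computed by the total orders along $S$ of the determinants of the diagonal blocks of $g$, and these are units of $K[t,1/P]$ with value $1$ at infinity.

We claim that $\ind_i$ is constant along a smooth connected curve $\beta:B\to\CY_I$. Near a closed point $b$, factorization and translation reduce us to the case $\beta(b)=e_0$ with $e\in Y(\BC)$. Choose a null arc $(e_0,e'_z)$. By Lemma \ref{lem: perturb}, $(\beta(s^{N+1}),e'_z)$ is a null arc too. So the index equals $-\ind_i(e')$ both at $b$ and at the generic point, which proves the claim.

Hence $\ind_i$ takes a single value on the closed points of each irreducible component of $\Spec R$. Let $\ind_i^N\le\ind_i$ be the number obtained by allowing only sections in $P^{-N}F_i(k[t])$. On the finite free module $P^{-N}F_i(R[t])/P^NF_i(R[t])$, the map $\alpha_y$ is given by a matrix, compatibly with passage to fibres. So the subsets $\{\ind_i^N=\ind_i\}$ are closed. They increase with $N$ and cover all closed points, so one of them is everything. The matrices then have locally constant rank, and since $R$ is reduced their kernels are subbundles.
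\end{proof}

In particular, for an $\CO$-point $y$ of $\CY_I$, the stabilizer at $s=0$ is the \emph{reduction} of $\Lambda_{y_K}$, meaning the image modulo $s$ of $\Lambda_{y_K}\cap\fe(\CO[t,1/P])$.

The lattices $\fe^{N}=\bigoplus_it^{N+\kappa i}E_i[[t]]$ are stable under triangular operators with coefficients in $\BC[[t]]$. Let $\CS_N$ be the Grassmannian of all subspaces between $\fe^N$ and $\fe^{-N}$, and let $\Sigma_N\subset\CS_N(\BC)$ consist of those of the form $\Lambda_y$ with $y\in Y(\BC)$. By Proposition \ref{prop: continuity} and ind-properness, $\Sigma_N$ is a countable union of closed subsets. Call an irreducible closed subvariety $W\subset\CS_N$ \emph{maximal} if it is maximal among those contained in $\Sigma_N$. Every $\Lambda_y$ lies in a maximal subvariety for large $N$, and every maximal subvariety is the image of an irreducible closed subvariety of $Y$.

The next proposition is the main step of the proof.

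\begin{prop}\label{prop: invariance}
Let $W\subset\CS_N$ be maximal, and let $\fa$ be the Lie algebra of its stabilizer in $\GL(\fe^{-N}/\fe^N)$. Then $\ad\fg(\BC[t])\subset\fa$.
\end{prop}

\begin{proof}
Fix a null arc $\gamma$, with support $S$ and loop $g$. Put $g_\infty=1$, and consider the morphism
\[
(\BP^1_K\setminus S)\times W_K\to\CS_{N,K},\qquad(x,\Lambda)\mapsto g_x^{-1}\Lambda .
\]
We claim that every $\overline K$-point of its image specializes to a point of $\Sigma_N$. After replacing $s$ by a root, we may assume that $x\in\BP^1(K)$ and $\Lambda=\Lambda_y$ with $y\in Y(K)$.

If $x\notin s\CO$, then $g_x\equiv1$ modulo $s$ by Proposition \ref{prop: rational}, and the specialization lies in $W$. If $x\in s\CO$, then the configuration $(\gamma,y_x)$ has a limit $e\in Y(\BC)$. Let $\Lambda'\subset\fe(K[t,1/(t-x)])$ consist of the sections whose expansion at $x$ lies in $g_x^{-1}\Lambda_y$. By \eqref{eq: local}, the stabilizer of $(\gamma,y_x)$ is $g\Lambda'$. Now $g$ is an automorphism of $\fe(\CO[t,1/P,1/(t-x)])$ which is congruent to $1$ modulo $s$. So $g\Lambda'$ and $\Lambda'$ have the same reduction. The reduction of the first is $\Lambda_e$, and that of the second is the specialization of $g_x^{-1}\Lambda_y$. This proves the claim.

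Let $Z$ be the closure of the image. It is irreducible and contains $W_K$. Let $Z_0$ be the special fibre of its closure in $\CS_{N,\CO}$. Then $Z_0$ contains $W$ and has pure dimension $\dim Z$. Every closed point of $Z_0$ is the specialization of a $\overline K$-point of any given dense open subset of $Z$, so $Z_0\subset\Sigma_N$ by the claim. Since $W$ is maximal, $\dim Z=\dim W$. Thus $Z=W_K$, and every $g_x$ stabilizes $W$. Differentiating in $x$ and using \eqref{eq: log derivative}, we find that
\[
\ad A(x+t)\in\fa\otimes K\qquad\text{for all }x\in K\setminus S .
\]

Let $\phi$ be a linear form on $\operatorname{End}(\fe^{-N}/\fe^N)$ which vanishes on $\fa$. The form $\phi\circ\ad$ on $\fg(\BC[[t]])$ depends on finitely many Taylor coefficients. Hence it is $\eta\mapsto(D\eta)(0)$ for a $\BC[\partial]$-linear map $D:\fg\to\BC[\partial]$. We have shown that the rational function $DA$ is zero. Expanding it in $s$ gives $D(A_m)=0$, and so $\phi(\ad(A_m\otimes f))=0$ for all $f\in\BC[t]$. Therefore all the $A_m$ lie in
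\[
\fg_W=\{a\in\fg\mid\ad(a\otimes f)\in\fa\text{ for all }f\in\BC[t]\}.
\]
This is a conformal subalgebra by \eqref{eq: bracket}. It is saturated, because a non-zero polynomial in $\partial_t$ is surjective on $\BC[t]$. As $\gamma$ was arbitrary, $\fg_W=\fg$.
\end{proof}

\section{Reconstruction of the reductive group}
\label{sec: group}
\begin{prop}\label{prop: reductive}
The radical $\fr$ is central in $\fg$, and $\fg=\Cur\fs\oplus\fr$.
\end{prop}

\begin{proof}
Let $W$ be maximal. By Proposition \ref{prop: continuity}, $\Lambda\mapsto\gr\Lambda$ is a morphism on $W$. The subspaces with a given associated graded form an affine space, and $W$ is complete, so this morphism has finite fibres. Let $\eta\in\fr(\BC[t])$. The one-parameter group $\exp(\tau\ad\eta)$ preserves $W$ by Proposition \ref{prop: invariance}. It acts on each $E_i((t))$ by scalar power series, so it does not change $\gr\Lambda$. Hence it fixes $W$ pointwise. Thus $[\eta,\Lambda_y]\subset\Lambda_y$ for all $y\in Y(\BC)$, and by Proposition \ref{prop: continuity} also for $y\in Y(K)$.

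Apply this to the label of a null arc at $z\in S$. By \eqref{eq: local}, $g_z^{-1}\eta$ normalizes $\fe(K[[t]])$. Its bracket with $L$ is its derivative, so $g_z^{-1}\eta$ has no pole. It follows that the restriction of $g^{-1}$ to $\fr(K[t,1/P])$ has polynomial coefficients. It equals $1$ at infinity, so it is the identity. Taking logarithms, $\xi_m\otimes t^{-1}$ commutes with $b\otimes t^n$ for $b\in\fr$ and $n\ge0$. Applying this to $1\in U$ gives $b_{(n)}\xi_m=0$. The centralizer of $\fr$ in $\fg$ is a saturated subalgebra, so it is all of $\fg$.

Now $\fg(\BC[t])$ is a central extension of $\fs[t]$. Since $H_2(\fs[t])=0$ \cite{KL}, its derived algebra meets $\fr(\BC[t])$ trivially. So if $a\in\fr$ lies in the derived algebra of $\fg$, then $a\otimes f=0$ for all $f\in\BC[t]$, and $a=0$. The derived algebra of $\fg$ therefore maps isomorphically onto $\Cur\fs$.
\end{proof}

Let $H$ be the adjoint group of $\fs$. We attach two invariants to a configuration $y$ over a field $k$.

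First, let $\pi(y)$ be the image of $\Lambda_y\cap\fg(k[t,1/P])$ in $\fs\otimes k[t,1/P]$. For a null arc, write $\xi=\xi^{\fs}+\xi^{\fr}$ and $h=\exp(\xi^{\fs})\in H(K[[t^{-1}]])$. Proposition \ref{prop: rational} shows that $h\in H(K[t,1/P])$ and $\pi(\gamma)=h\cdot(\fs\otimes K[t])$. So for $y\in Y(\BC)$, the lattice $\pi(y)$ is a point of the closed sub-ind-scheme $\Gr_H\subset\Gr_{\GL(\fs)}$ (see \cite{Z} for these spaces). By Proposition \ref{prop: continuity} we obtain morphisms
\[
\pi:(\CY_I)_{\red}\to\Gr_{H,I},
\]
compatible with units, diagonals and factorization.

Second, \eqref{eq: local} shows, for a configuration over $\BC$, that $\Lambda_y$ contains an element $L+\eta$ with $\eta\in\fg(\BC[t,1/P])$. It also shows that the $\fr$-component of $\eta$ is unique modulo polynomials, because $g$ does not change the $\fr$-components of elements of $\fg(K[t,1/P])$. Let $\rho(y)$ be this polar part. On the span of $L$ and the sections of $\fg$, the kernel of $\alpha_y$ has dimension one more than on the sections of $\fg$ alone. As in Proposition \ref{prop: continuity}, it is therefore a subbundle in reduced families, and $\rho$ is a morphism on $(\CY_I)_{\red}$. For a null arc we may take $L+\eta=gL$, which gives $\rho(\gamma)=\partial_t\xi^{\fr}$.

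The loop $h$ is determined by $\pi(\gamma)$, as $h(\infty)=1$. Likewise $\xi^{\fr}$ is determined by $\rho(\gamma)$. Hence:
\begin{equation}\label{eq: determined}
\text{a null arc is determined by its support and its invariants $(\pi,\rho)$ over $K$.}
\end{equation}

\begin{lem}\label{lem: injective}
The map $(\pi,\rho)$ is injective on $Y(\BC)$.
\end{lem}

\begin{proof}
Suppose first that $e$ has the same invariants as $1$, and choose a null arc $(e_0,e'_z)$. By Lemma \ref{lem: perturb}, applied to the curve $u\mapsto e_u$, the pair $(e_x,e'_z)$ is a null arc when $x$ is a high power of $s$. View both arcs as having support $\{0,x,z\}$. They have the same invariants, so they coincide by \eqref{eq: determined}. Comparing their labels at $0$ gives $e=1$.

Now suppose that $y$ and $\tilde y$ have the same invariants, and let $(y_0,y'_z)$ be a null arc. The limit of $(\tilde y_0,y'_z)$ has the same invariants as $1$, so it is $1$. Thus this pair is a null arc as well, and \eqref{eq: determined} gives $\tilde y=y$.
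\end{proof}

On $Y_{\red}$, the morphism $\rho$ takes values in the vector space $\fr\otimes t^{-1}\simeq\fr$. It is locally constant, since $Y$ is ind-proper. Define the \emph{class} of $y$ to be
\[
([\pi(y)],\rho(y))\in\pi_1(H)\times\fr,
\]
where $[\pi(y)]$ is the connected component of $\Gr_H$ containing $\pi(y)$. A configuration with labels $y_j$ at $z_j$ has $\rho=\sum_j\rho(y_j)\otimes(t-z_j)^{-1}$. So the class of a limit is the sum of the classes of the labels. The classes which occur therefore form a countable monoid $\Pi$, and by invertibility it is a group. For $p\in\Pi$, let $Y_p$ be the open and closed locus of points of class $p$, and let $\bar p\in\pi_1(H)$ be the image of $p$.

\begin{lem}\label{lem: surjective}
The map $\pi$ is a bijection from $Y_p(\BC)$ to the points of the component $\bar p$ of $\Gr_H$.
\end{lem}

\begin{proof}
By Proposition \ref{prop: invariance}, the image in $\Gr_H$ of a maximal subvariety is stable under $H(\BC[[t]])$. So $\pi(Y_p)$ is a union of Schubert varieties. Let $X_p$ be the set of dominant coweights $\lambda$ with $t^\lambda\in\pi(Y_p)$. It is non-empty and closed under going down in the dominance order. The labels $t^\lambda$ and $t^\mu$ collide to $t^{\lambda+\mu}$, so $X_p+X_q\subset X_{p+q}$.

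By the definition of $\fg$, for each simple factor of $\fs$ there is a null arc whose loop $h$ is non-trivial in that factor, and so has a pole there. Hence some $X_q$ contains a coweight which is non-zero in that factor. Adding an element of $X_{-q}$ and summing over the factors, we find $\lambda\in X_0$ which is non-zero in every factor. It is a strictly positive combination of all the simple coroots. So if $\mu\in X_p$, every dominant coweight of class $\bar p$ is at most $\mu+n\lambda\in X_p$ for large $n$. This proves surjectivity, and injectivity is Lemma \ref{lem: injective}.
\end{proof}

\begin{thm}\label{thm: main}
Let $\CY$ be a proper factorization group of dimension one and finite rank. Then $\pi_0(Y)=\Pi$, and $\pi$ maps each component of $Y_{\red}$ isomorphically onto a component of $\Gr_H$.

If $\Pi$ is finitely generated, there is a connected reductive group $G$ with $\pi_1(G)=\Pi$, together with bijections
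\[
\CY(R,S)\simeq\Gr_G(R,S)
\]
for all integral domains $R$ and finite sets $S\subset\BA^1(R)$, which are functorial and compatible with factorization. If $Y$ is connected, then $G$ is semisimple and simply connected, and these bijections come from isomorphisms $(\CY_I)_{\red}\simeq\Gr_{G,I}$.
\end{thm}

\begin{proof}
For a tuple $\lambda=(\lambda_i)_{i\in I}$ of dominant coweights, let $\Gr^\lambda_I\subset\Gr_{H,I}$ be the closure of the product of the corresponding Schubert varieties over the locus of distinct points. We recall why it is normal. It is the image of the global convolution variety under a projective morphism $q$, and the convolution variety is normal and flat over $X^I$ \cite[Lecture III]{Z}. Schubert varieties are normal with rational singularities \cite{Ku}. So on each fibre over $X^I$, the derived direct image of the structure sheaf is the structure sheaf of the image. By cohomology and base change and Nakayama's lemma, the direct image under $q$ of the structure sheaf is the structure sheaf of $\Gr^\lambda_I$, which is therefore normal.

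For $p\in\Pi^I$, let $\CY_{I,p}\subset\CY_I$ be the reduced closure of the configurations of distinct points with labels in the $Y_{p_i}$. Let $\Gr_{H,I,p}$ be the union of the $\Gr_I^\lambda$ with $\lambda_i$ of class $\bar p_i$. The morphism
\begin{equation}\label{eq: pieces}
\pi:\CY_{I,p}\to\Gr_{H,I,p}
\end{equation}
is surjective by Lemma \ref{lem: surjective} and ind-properness. It is injective on points, because the classes of the labels are determined by $p$. Each $\Gr^\lambda_I$ is covered by the images of countably many subvarieties proper over $X^I$, so it is the image of one of them. A proper bijection onto a normal complex variety is an isomorphism. Hence \eqref{eq: pieces} is an isomorphism, and the case $|I|=1$ gives the first claim.

Let $T\subset H$ be a maximal torus, and suppose that $\Pi$ is finitely generated. Then
\[
X_*=\{(\lambda,a)\in X_*(T)\times\fr\mid([\lambda],a)\in\Pi\}
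\]
is a lattice. It contains the coroots $(\alpha^\vee,0)$, and the roots of $H$ pull back to it. This is the root datum of a connected reductive group $G$, with adjoint group $H$ and $\pi_1(G)=\Pi$. A point of $\Gr_G$ is the same as a point of $\Gr_H$ together with a compatible class in $\Pi$. So we have a bijection $Y(\BC)\simeq\Gr_G(\BC)$, and hence bijections $\CY_I(\BC)\simeq\Gr_{G,I}(\BC)$.

The argument for \eqref{eq: pieces} applies equally to $\Gr_G$ in place of $\CY$. Thus these bijections restrict to isomorphisms between the pieces indexed by $p$ on the two sides. Every closed point lies in one of these countably many pieces, as we see by inserting units. So every point with values in an integral domain does too. This defines the bijections in the statement. Their independence of the piece, and all the compatibilities, are identities between morphisms of reduced ind-schemes which hold on closed points.

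If $Y$ is connected, then $\Pi=0$, the group $G$ is the simply connected cover of $H$, and there is only one piece. Finally, $\Gr_{G,I}$ is reduced for semisimple $G$ (see \cite[section 1.1]{T}).
\end{proof}

\begin{rmk}
The theorem does not classify the nilpotent structure, nor the action of changes of coordinate, and both can vary. For a reductive subgroup $G$ of any linear algebraic group $G'$, the formal completion of $\Gr_{G'}$ along $\Gr_G$ is a proper factorization group of finite rank. One can also replace the trivial $G$-bundle in the definition of $\Gr_G$ by the bundle induced from the canonical bundle through a cocharacter; this changes nothing over $\BA^1$.

Invertibility cannot be omitted either. The formal completion of $\Gr_{\GL_2}$ along the sublattices of the standard lattice is universal, ind-proper and of finite rank. Its reduced components are finite-dimensional, and not all of them are points.
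\end{rmk}

\section{Factorization groups and vertex algebras}
\label{sec: examples}
Let $V=\bigoplus_{n\ge0}V_n$ be a simple vertex operator algebra of CFT type, so that $V_0=\BC1$. Let $\CA$ be its universal factorization algebra; see \cite[3.4]{BD1}, \cite[Chapters 19 and 20]{FBZ} and \cite{C}. Over $\BA^1$ it consists of countably generated flat $\BC[z_i]_{i\in I}$-modules $\CA_I$, which satisfy the linear form of Definition \ref{defn: space}. The fibre at a configuration of $n$ distinct points is $V^{\otimes n}$. Taylor expansion at the origin takes the rational section $v_1\otimes\dots\otimes v_n$ to $v_1(z_1)\cdots v_n(z_n)1$.

To projectivize $\CA$ we need more than flatness. The argument below is a variant of the non-degeneracy of simple vertex operator algebras \cite{L}.

\begin{lem}\label{lem: projective}
The modules $\CA_I$ are projective.
\end{lem}

\begin{proof}
Pairing the Taylor expansion with an element $\phi$ of the graded dual of $V$ gives a polynomial, by homogeneity. We obtain a map $\CA_I\to\prod_\phi\BC[z_i]$, and we claim that it is injective on the fibre at every prime.

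Let $k$ be the residue field, and let $z_1,\dots,z_n\in k$ be the distinct coordinates. Consider the space of $\zeta\in V^{\otimes n}\otimes k$ all of whose correlation functions $\langle\phi,\zeta(z_1,\dots,z_n)1\rangle$ vanish. For such a $\zeta$ and $b\in V$, the rational function $\langle\phi,b(w)\zeta(z_1,\dots,z_n)1\rangle$ has zero expansion at $w=\infty$, and hence at each $z_j$. So this space is stable under the modes of $V$ acting on each factor separately. The module $V^{\otimes n}\otimes k$ is simple by the density theorem, and the space does not contain $1^{\otimes n}$. It is therefore zero.

A map of flat modules over a Noetherian ring which is injective on all fibres is universally injective. A product of copies of the ring is flat and Mittag-Leffler, so $\CA_I$ is Mittag-Leffler. Finally, a countably generated flat Mittag-Leffler module is projective \cite{RG}.
\end{proof}

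\begin{defn}
Let $\CP(V)(R,S)$ be the set of line subbundles $\ell\subset\CA(R,S)$ with the following property. For every partition $S=S_1\sqcup S_2$, over the open subset of $\Spec R$ where $S_1$ and $S_2$ are disjoint, $\ell$ is a tensor product of line subbundles of $\CA(R,S_1)$ and $\CA(R,S_2)$.
\end{defn}

The property can be tested on Artinian local rings, where it says that $\ell$ is spanned by a pure tensor. So $\CP(V)$ inherits units, the connection, factorization and universality from $\CA$. By Lemma \ref{lem: projective}, all the line subbundles of $\CA_I$ form an ind-projective ind-scheme over $X^I$. Fix a closed subscheme of it of finite type, and a partition of $I$. Let $\mathcal{J}$ be the ideal of the complement of the disjoint locus, and let $\mathcal{I}$ be the ideal of the closure of the Segre locus. The condition for this partition says that $\mathcal{J}^m\mathcal{I}$ pulls back to zero for some $m$. Hence $\CP(V)_I$ is an ind-projective ind-scheme.

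The fibre of $\CP(V)$ is $\BP(V)$. The dual of the tautological line bundle is factorizable, and its space of sections on the fibre is $V^*$. In this sense $V$ is the linearization of $\CP(V)$.

\begin{prop}\label{prop: spanning}
Let $\CY\subset\CP(V)$ be a closed universal factorization subspace such that $Y(\BC)$ spans $V$. Then $\CY$ is a proper factorization group.
\end{prop}

\begin{proof}
Let $[v]\in Y(\BC)$, and let $v_h$ be the non-zero component of $v$ of highest weight $h$. As $V$ is simple, the vectors $u_{(n)}v_h$ span $V$. So the coefficient $c$ of the vacuum in $u(1)v_h$ is non-zero for some $u$, and by linearity we may take $[u]\in Y(\BC)$. Dilations preserve $Y$, so $[s^{L_0}u]\in Y(K)$. Now
\[
s^h\,(s^{L_0}u)(s)\,v=s^{L_0}\,u(1)\,s^{h-L_0}v\in c1+sV[[s]] .
\]
Thus $([v]_0,[s^{L_0}u]_s)$ is a null arc.
\end{proof}

\begin{thm}\label{thm: projective}
The space $\CP(V)$ is a proper factorization group. Every isomorphism $\CP(V)\simeq\CP(V')$ of universal factorization spaces is induced by a unique isomorphism of graded vertex algebras.
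\end{thm}

\begin{proof}
The first claim is a case of Proposition \ref{prop: spanning}. An isomorphism is determined by its effect on the fibre. There it preserves the ample generator of the Picard group, so it comes from a linear isomorphism $\psi:V\to V'$, which we normalize by $\psi(1)=1$. Compatibility with dilations shows that $\psi$ is graded. Compatibility with the arcs $([v]_0,[u]_s)$ gives
\[
(\psi u)(s)\psi v=c(u,v)\,\psi(u(s)v),\qquad c(u,v)\in K^\times .
\]
By Lemma \ref{lem: projective}, both $(\psi u)(s)\psi v$ and $\psi(u(s)v)$ define injective $K$-linear maps $V\otimes V\otimes K\to V'((s))$. Additivity in $u$ and in $v$ then shows that $c(u,v)$ is constant, and $c(1,1)=1$.
\end{proof}

A graded automorphism of the Moonshine module $V^\natural$ fixes the identity of the Griess algebra, and so fixes the conformal vector. By \cite{FLM}, the automorphism group of $\CP(V^\natural)$ is therefore the Monster.

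We conclude by combining this construction with the classification.

\begin{thm}\label{thm: converse}
Suppose that $V\ne\BC$ is spanned by $Y(\BC)$, where $\CY\subset\CP(V)$ is a closed universal factorization subspace of finite rank. Then $V_1\ne0$. If $Y$ is connected, then $V$ is isomorphic as a vertex algebra to the integrable affine vertex algebra of a semisimple Lie algebra at a positive integral level.
\end{thm}

\begin{proof}
By Proposition \ref{prop: spanning}, the results of section \ref{sec: group} apply to $\CY$. The conformal algebra $\fh$ is a subalgebra of $V/\BC1$, and it acts on $\BP(V)$ through the modes of $V$.

If $\fs=0$, then $Y_{\red}$ is discrete. The coordinate changes $t\mapsto t/(1-ct)$ then fix each of its points, so $L_1V=0$. This gives $2L_0=[L_1,L_{-1}]=0$ and $V=\BC$. Hence $\fs\ne0$. The Lie algebra $V/(\partial V+\BC1)$, with bracket $a_{(0)}b$, is graded by weight minus one. It contains $\fs$, because $\fs$ acts faithfully on $\Cur\fs\subset V/\BC1$. A positively graded Lie algebra has no non-zero semisimple subalgebra, so $V_1\ne0$.

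Now let $Y$ be connected, so that $Y_{\red}\simeq\Gr_G$. The preimage of $\Cur\fs$ in $V$ is a central extension by $\BC1$. So the vertex subalgebra $V^0$ which it generates is a quotient of a universal affine vertex algebra of $\fs$. Every point of $Y$ lies on an irreducible curve through $1$. A branch of this curve at $1$ is a null arc with $\rho=0$, so it is $\exp(\xi)\cdot1$ with all $\xi_m\in\Cur\fs$. Hence the curve lies in $\BP(V^0)$, and $V=V^0$.

Let $e$ be a highest root vector in a simple factor of $\fs$. The arc $\exp(se/t)$ in $\Gr_G$ is a null arc with $\xi=se\otimes t^{-1}$, and like every arc it lies in a finite-dimensional subspace of $\BP(V)$. The vectors $e_{(-1)}^m1$ thus span a finite-dimensional space. They have distinct weights for $\fs$, so they vanish for large $m$. This is the integrability condition, and it forces $V$ to be the simple quotient at a non-negative integral level \cite{K1}. The level is positive on each factor because $\Cur\fs$ embeds in $V/\BC1$.
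\end{proof}

\end{document}
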